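\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathcal E}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\hnu}{\hat\nu_+}

\begin{document}

\title[Weyl functional on 6-manifolds]{The Weyl functional on 6-manifolds of positive scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that every smooth closed simply connected 6-manifold carries metrics of positive scalar curvature for which
$$\int_M|W_g|^3d\mu_g$$
is arbitrarily small. The same metrics make every pointwise conformal invariant of weight $-6$ small in $L^1$. Hence the conformal sphere theorem of Chang, Gursky and Yang has no 6-dimensional counterpart, and Gursky's bound $\chi\leq 2$ for conformally flat 6-manifolds of positive scalar curvature fails as soon as an arbitrarily small Weyl energy is allowed.

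The main tool is a gluing theorem along surfaces, which is built from hyperbolic knot complements. It also shows that surgery on a 2-sphere does not increase the infimum of the energy, and it yields examples with any finitely presented fundamental group.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and statement of main results}

Let $(M^n,g)$ be a smooth closed connected Riemannian manifold of dimension $n\geq4$, with curvature tensor $\Rm$, scalar curvature $s_g$ and Weyl tensor $W_g$. Two basic invariants of the conformal class $[g]$ are the \textit{Yamabe constant} $Y(M,[g])$, which is positive exactly when $[g]$ contains a metric of positive scalar curvature, and the \textit{Weyl functional}
$$\mathcal W(M,[g]):=\int_M|W_g|^{\frac n2}d\mu_g ,\qquad |W|^2=W_{ijkl}W^{ijkl}.$$
The infimum of $\mathcal W$ over all metrics was studied by O. Kobayashi \cite{Ko85}. Here we are interested in
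$$\nu_+(M):=\inf\{\mathcal W(M,[g])\mid Y(M,[g])>0\},$$
which was considered in dimension 4 by Sung \cite{Sung}.

If $\mathcal W$ vanishes and $Y$ is positive, the topology of $M$ is strongly restricted by the work of Kuiper \cite{Ku} and Schoen and Yau \cite{SY}. In two particular dimensions the Euler characteristic alone detects the sphere.

\begin{Theorem}[Gursky \cite{Gur94}]\label{gursky}
Let $(M,g)$ be a closed locally conformally flat manifold of dimension $4$ or $6$ with positive scalar curvature. Then $\chi(M)\leq2$, and if $\chi(M)>0$, then $(M,g)$ is conformal to the round sphere or the round real projective space.
\end{Theorem}

In dimension 4 this is a stable phenomenon. The Chern--Gauss--Bonnet formula and Aubin's inequality give
\begin{equation}\label{four}
\mathcal W(M^4,[g])\geq 32\pi^2(\chi(M)-2)\qquad\text{whenever } Y(M,[g])>0 .
\end{equation}
Sharper bounds of this kind are found in \cite{Gur98}, and there is an optimal sphere theorem.

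\begin{Theorem}[Chang--Gursky--Yang \cite{CGY}]\label{cgy}
A closed Riemannian 4-manifold with $Y(M,[g])>0$ and $\mathcal W(M,[g])<16\pi^2\chi(M)$ is diffeomorphic to $S^4$ or $\mathbb{RP}^4$.
\end{Theorem}

In particular $S^4$ is the only simply connected 4-manifold with $\nu_+=0$.

Do (\ref{four}) and Theorem \ref{cgy} extend to higher dimensions, with some constants? In odd dimensions $\chi$ vanishes. In even dimensions $n\geq8$ the answer is negative for an elementary reason. The product of the unit sphere $S^{n-4}$ with a closed hyperbolic 4-manifold is conformally flat, has nonnegative scalar curvature, and can have arbitrarily large Euler characteristic; a slight shrinking of the sphere makes the scalar curvature positive. Dimension 6 is the remaining case, and there Theorem \ref{gursky} rules out all conformally flat counterexamples. The known integral pinching theorems, such as those of Bour and Carron \cite{BC}, compare the curvature with the \textit{size} of the Yamabe constant, and do not decide the question when only its sign is known.

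We show that the answer in dimension 6 is negative, and that it fails on every simply connected manifold other than the sphere. One could hope to rescue a sphere theorem by using more conformal invariants, so we treat all of them together. In dimension 6 the pointwise scalar conformal invariants of weight $-6$ form a 3-dimensional space. It is spanned by two complete contractions of $W\otimes W\otimes W$ and the invariant $I_g$ of Fefferman and Graham \cite{FG}; see \cite[Section 2]{Case}. Put
$$\E(g):=\int_M(|W_g|^3+|I_g|)\,d\mu_g,\qquad \hnu(M):=\inf\{\E(g)\mid Y(M,[g])>0\}.$$
Then $\E$ is conformally invariant and $0\leq\nu_+\leq\hnu$.

\begin{Theorem}\label{main}
Every smooth closed simply connected 6-manifold $M$ satisfies
$$\nu_+(M)=\hnu(M)=0.$$
That is, for every $\epsilon>0$ there is a smooth metric $g$ on $M$ with $s_g>0$ and $\E(g)<\epsilon$.
\end{Theorem}

The existence of some metric of positive scalar curvature on these manifolds is due to Gromov and Lawson \cite{GL}. Their surgery inserts a piece whose Weyl energy is not small, and we replace it by the following construction. A \textit{handlebody} is an orientable 3-dimensional one, and may be a ball.

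\begin{Theorem}\label{glue}
Let $(M,g)$ be a closed connected oriented Riemannian 6-manifold with $Y(M,[g])>0$. Let $\Sigma\subset M$ be a closed connected oriented surface with a trivialized tubular neighborhood $\Sigma\times D^4$, and let $V$ be a handlebody with $\partial V=\Sigma$. Then for every $\epsilon>0$ there is a smooth embedding $\iota:V\rightarrow S^3$ such that, with $E:=S^3-\mathrm{int}\,\iota(V)$, the manifold
$$M':=(M-\Sigma\times\mathrm{int}\,D^4)\cup_{\Sigma\times S^3}(E\times S^3)$$
has a smooth metric $g'$ with
$$Y(M',[g'])>0\qquad\text{and}\qquad\E(g')<\E(g)+\epsilon .$$
\end{Theorem}

The embedding $\iota$ may depend on $\epsilon$. If $\Sigma$ is a sphere, however, $E$ is a ball and $M'$ is the result of the usual surgery. Hence:

\begin{Corollary}\label{surgery}
If $M'$ is obtained from a closed connected oriented 6-manifold $M$ by surgery on a 2-sphere, then $\hnu(M')\leq\hnu(M)$.
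\end{Corollary}

The idea behind Theorem \ref{glue} is as follows. After a cheap modification of the metric, $M-\Sigma$ has an end conformal to (hyperbolic funnel)$\times S^3$. This is the same conformal picture as in \cite{SY, ADH}. The product is conformally flat and scalar-flat. By a theorem of Purcell and Souto \cite{PS}, an arbitrarily long piece of the funnel is almost isometric to a piece of a hyperbolic knot complement, and the cusp of the latter can be closed up by collapsing. What remains is to keep the Yamabe constant positive. This requires adding a definite amount of total scalar curvature. At depth $R$ the funnel has volume of order $e^{2R}$, so a perturbation of size $e^{-2R}$ suffices, and its energy tends to zero.

Theorem \ref{glue} is proved in Section 2 and Theorem \ref{main} in Section 3. Section 4 contains consequences, including examples with prescribed fundamental group.

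\section{Proof of Theorem \ref{glue}}

\subsection{Preliminaries}

From now on $n=6$. With $\Delta=\mathrm{div}\,\nabla$, the conformal Laplacian and its quadratic form are
$$L_g=-5\Delta_g+s_g,\qquad Q_g(\psi)=\int(5|d\psi|^2+s_g\psi^2)\,d\mu_g .$$
For positive functions $u$ and $\rho$,
\begin{equation}\label{cov}
s_{ug}=u^{-2}L_gu,\qquad L_{\rho^{-2}g}(\rho^2\varphi)=\rho^4L_g\varphi .
\end{equation}
On a closed manifold, $Y(M,[g])>0$ holds iff $Q_g$ is positive definite. In that case the solution of $L_g\varphi=1$ is positive and invariant under all isometries.

Write $e_g=|W_g|^3+|I_g|$. The invariant $I_g$ is a linear combination of complete contractions of $\nabla W\otimes\nabla W$, $W\otimes\nabla^2W$ and $W\otimes W\otimes\Rm$ \cite{FG}. Apart from the conformal invariance of $e_gd\mu_g$, we only use the resulting bound
\begin{equation}\label{dens}
e_g\leq C\left(|\nabla W|^2+|W||\nabla^2W|+|W|^2|\Rm|\right).
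\end{equation}
The functional $\E$ is continuous in the $C^4$ topology and the condition $Y>0$ is open in the $C^2$ topology. It is therefore enough to construct metrics of class $C^4$, which can be smoothed afterwards.

Throughout, $\beta:\R\rightarrow[0,1]$ is a fixed smooth nonincreasing function equal to 1 on $(-\infty,0]$ and to 0 on $[1,\infty)$.

\subsection{Approximation lemma}

Lemmas that make a metric standard near a point, with little change of the Yamabe constant and the Weyl functional, appear in \cite{Ko85, Ko87, ABKS, Sung}. In dimension 6 the logarithmic cutoff of \cite{Ko87} works along surfaces too.

\begin{Lemma}\label{approx}
Let $(M,g)$ be closed with $Y(M,[g])>0$, and let $\Sigma\subset M$ be a finite set or a closed surface. Let $g_1$ be a smooth metric near $\Sigma$ which equals $g$ on $TM|_\Sigma$. For every $\epsilon>0$ there is a smooth metric $\bar g$ on $M$, equal to $g_1$ near $\Sigma$, with
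$$Y(M,[\bar g])>0\qquad\text{and}\qquad|\E(\bar g)-\E(g)|<\epsilon.$$
If a compact group preserves $g$, $\Sigma$ and $g_1$, then $\bar g$ can be taken invariant.
\end{Lemma}
\begin{proof}
Let $r$ be the distance to $\Sigma$. For large $T$ put
$$\zeta=\beta(2+T^{-1}\log r),\qquad \bar g=g+\zeta\,(g_1-g).$$
Then $\bar g=g_1$ for $r\leq e^{-2T}$ and $\bar g=g$ for $r\geq e^{-T}$. We have $|g_1-g|\leq Cr$ and $|\nabla^j\zeta|\leq CT^{-1}r^{-j}$ for $1\leq j\leq4$. Hence
$$|\bar g-g|\leq Ce^{-T},\qquad |\nabla^j(\bar g-g)|\leq C(1+T^{-1}r^{1-j})\quad(1\leq j\leq 4).$$
It follows that $|\nabla^j\Rm_{\bar g}|\leq C(1+T^{-1}r^{-1-j})$ for $j=0,1,2$. By (\ref{dens}),
$$e_{\bar g}\leq C(r^{-3}+T^{-2}r^{-4})\qquad\text{for } e^{-2T}\leq r\leq e^{-T},$$
while $e_{\bar g}$ is bounded for $r\leq e^{-2T}$. As $\Sigma$ has codimension at least 4, the level sets of $r$ have volume at most $Cr^3$. Thus
$$|\E(\bar g)-\E(g)|\leq C(e^{-T}+T^{-1}).$$

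Moreover $|s_{\bar g}-s_g|\leq C/r$, with support in $\{r\leq e^{-T}\}$, so $s_{\bar g}-s_g\rightarrow0$ in $L^3$. The H\"older inequality and the Sobolev embedding $L^2_1\subset L^3$ give
$$|Q_{\bar g}(\psi)-Q_g(\psi)|\leq o(1)\,\|\psi\|^2_{L^2_1}\qquad\text{as }T\rightarrow\infty,$$
uniformly in $\psi$. Since $Q_g(\psi)\geq c\|\psi\|^2_{L^2_1}$ for some $c>0$, the form $Q_{\bar g}$ is positive definite for large $T$.
\end{proof}

\subsection{Shrinking the sphere factor}

Let $g_{S^3}$ be the unit round metric. For a Riemannian 3-manifold $(N,h)$ and a function $v$ on $N$, put
$$k_v=h+e^{-2v}g_{S^3}\qquad\text{on }N\times S^3 .$$
The warped product formulas read
\begin{align}
s_{k_v}&=s_h+6e^{2v}+6\Delta_hv-12|dv|^2,\label{warp}\\
\Delta_{k_v}u&=\Delta_hu-3\langle dv,du\rangle_h+e^{2v}\Delta_{S^3}u.\label{lap}
\end{align}
If $h$ has constant curvature $-1$, then $k_0$ is conformally flat and scalar-flat, and
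\begin{equation}\label{warp2}
s_{k_v}\geq6\left(2v+\Delta_hv-2|dv|^2\right).
\end{equation}
We need a compactly supported $v$ that raises the scalar curvature. Define the $C^9$ function
$$b(\tau)=\cos^{10}(\tau/10)\ \text{ for }|\tau|\leq5\pi,\qquad b(\tau)=0\ \text{ otherwise}.$$
Note that $5\pi<16$ and $(b')^2\leq b$.

\begin{Lemma}\label{bump}
Suppose that $h$ has constant curvature $-1$, and let $\tau$ be a function with
$$\big||d\tau|^2-1\big|\leq\tfrac1{100},\qquad\big||\Delta_h\tau|-2\big|\leq\tfrac1{100}$$
wherever $|\tau|\leq5\pi$. If $0<\eta\leq\frac1{12}$ and $v=\eta\, b(\tau)$, then $s_{k_v}\geq\eta\, b(\tau)$.
\end{Lemma}
\begin{proof}
For $|\tau|<5\pi$ and $x=\tan(\tau/10)$ we have
$$b'=-xb,\qquad b''=(0.9x^2-0.1)\,b .$$
Therefore
$$|d\tau|^2b''+(\Delta_h\tau)b'+2b\geq(0.89x^2-2.01|x|+1.89)\,b\geq\tfrac12b.$$
Also $|dv|^2\leq2\eta^2b$. By (\ref{warp2}), $s_{k_v}\geq6\eta(\frac12-4\eta)b\geq\eta b$.
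\end{proof}

\subsection{Closing a cusp}

Collapsing a torus with bounded curvature, and changing the collapsed direction along the way, is a technique of Cheeger and Gromov \cite{CG}. We have to carry it out without creating negative scalar curvature.

\begin{Lemma}\label{cusp}
Let $(N,h)$ be a complete orientable hyperbolic 3-manifold of finite volume with one cusp, and let $\hat N$ be any Dehn filling of $N$. For every compact $K\subset N$ and $\epsilon>0$ there is a $C^4$ metric on $\hat N\times S^3$ which equals $h+g_{S^3}$ on $K\times S^3$, has nonnegative scalar curvature, and has $\E<\epsilon$.
\end{Lemma}
\begin{proof}
Choose a horospherical torus beyond $K$ of small area $A$. Beyond this torus
$$h=d\tau^2+e^{-2\tau}(dx^2+dy^2),\qquad\tau\geq0,\quad(x,y)\in\R^2/\Lambda .$$
We choose the $x$-axis along the filling slope, whose length is then a fixed multiple of $\sqrt A$. We alter the metric on $\{\tau\geq0\}\times S^3$ in four stages.

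(a) Let $\eta=\frac1{12}$, and define $v(\tau)$ by
$$v(0)=0,\qquad v'(\tau)=\eta\, b'(\tau-16)\,\beta(\tau-16).$$
For $\tau\leq16$ we have $v=\eta b(\tau-16)$. Since $|d\tau|=1$ and $\Delta_h\tau=-2$, Lemma \ref{bump} gives $s_{k_v}\geq0$ there. On $[16,17]$,
$$-\tfrac{\eta}{10}\leq v'\leq0,\qquad v\geq\tfrac{9\eta}{10},\qquad v''\geq-\tfrac{\eta}{10},$$
where the last inequality uses $b'\beta'\geq0$. So $2v+v''-2v'-2(v')^2>0$, and $s_{k_v}>0$ by (\ref{warp2}). For $\tau\geq17$ the function $v$ is a positive constant $v_0$. We keep this value from now on and alter only the 3-dimensional metric. By (\ref{warp}) it suffices to keep the scalar curvature of the latter at least $-6-c$, where $c=6(e^{2v_0}-1)>0$.

(b) For $\tau\geq17$ replace $e^{-2\tau}$ by $e^{-2F(\tau)}$, where $F=\tau$ near $\tau=17$ and $F'$ decreases from 1 to 0 with $F''\geq-c/4$. The scalar curvature is $4F''-6(F')^2\geq-6-c$. After an interval of length independent of $A$, the metric is a flat product. Its cross-section has area $A_1$ comparable to $A$, and the slope has length $\ell$ comparable to $\sqrt A$.

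(c) Rescale $x$ and $y$ so that this product is $d\tau^2+dx^2+dy^2$, and continue it by
$$d\tau^2+e^{2q(\tau)}dx^2+e^{-2q(\tau)}dy^2 .$$
Here $q$ increases from $0$ to $\log(1/\ell)$ on an interval of length $O(|\log A|)$ and is constant near both ends. We take $0\leq q'\leq1$, with higher derivatives bounded independently of $A$. The scalar curvature is $-2(q')^2\geq-2$. The area of the cross-section stays equal to $A_1$, and the slope now has length 1.

(d) Fix a rotationally symmetric disk $D$ of nonnegative curvature, which is a product near its boundary circle of length 1. The last torus is isometric to $(\partial D\times\R)/\Z$, where the slope is $\partial D$, and the generator of $\Z$ acts by a rotation of $D$ and a translation by $A_1$. Attach the solid torus $(D\times\R)/\Z$.

The result is a metric of nonnegative scalar curvature on $\hat N\times S^3$. It is conformally flat outside the altered region. That region has volume $O(A|\log A|)$, and on it $\Rm$, $\nabla\Rm$ and $\nabla^2\Rm$ are bounded independently of $A$. By (\ref{dens}), $\E\rightarrow0$ as $A\rightarrow0$.
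\end{proof}

\subsection{Main proof}

We use two facts on Kleinian groups. The first is Koebe's retrosection theorem \cite{Koebe}. For every conformal structure on the boundary $\Sigma$ of a handlebody $V$, there is a Schottky group $\Gamma$, with domain of discontinuity $\Omega\subset S^2$, and a diffeomorphism $V\cong(\HH^3\cup\Omega)/\Gamma$ which is conformal on the boundary. If $V$ is a ball, $\Gamma$ is trivial. The second is the following.

\begin{Theorem}[Purcell--Souto {\cite[Theorem 1.1]{PS}}]\label{ps}
Let $H$ be a complete hyperbolic 3-manifold with finitely generated fundamental group and a single topological end. If $H$ is homeomorphic to a submanifold of $S^3$, then $H$ is a geometric limit of hyperbolic knot complements $(N_j,h_j)$ in $S^3$.
\end{Theorem}

Geometric convergence provides, for each compact domain $K\subset H$ and all large $j$, smooth embeddings $\iota_j:K\rightarrow N_j$ such that $\iota_j^*h_j$ converges in $C^\infty$ to the metric of $H$; see \cite[Section E.1]{BP}.

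\medskip
\noindent\textbf{Step 1. A hyperbolic end.}
Apply Koebe's theorem to the conformal structure of $g|_\Sigma$, and put $(H,h)=\HH^3/\Gamma$. For $(x,y)\in\R^2\times(\R^4-\{0\})$ we have
$$\frac{|dx|^2+|dy|^2}{|y|^2}=\frac{|dx|^2+(d|y|)^2}{|y|^2}+g_{S^3}.$$
So $S^6-S^2$ is conformal to $\HH^3\times S^3$, and $\Gamma\times SO(4)$ acts conformally on $S^6$. The quotient by $\Gamma$ of the complement of the limit set is a closed conformally flat manifold
$$Z=(H\times S^3)\cup\Sigma .$$
Choose an $SO(4)$-invariant metric $g_Z$ in its conformal class which induces $g|_\Sigma$ on $\Sigma$.

The $y$-directions give an orthonormal framing of the normal bundle of $\Sigma$ in $Z$. Orthonormalize the given framing in $M$, and identify neighborhoods of $\Sigma$ in $Z$ and in $M$ by the normal exponential maps. Then $g_Z=g$ on $TM|_\Sigma$. By Lemma \ref{approx} we may assume, at an arbitrarily small cost in $\E$, that $g=g_Z$ near $\Sigma$.

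Define the function $\rho$ on $H$ by $h+g_{S^3}=\rho^{-2}g_Z$, and put $t=-\log\rho$. Locally near $\Sigma$ we have $\rho=|y|e^f$ with $f$ smooth across $\Sigma$. Therefore, as $t\rightarrow\infty$,
\begin{equation}\label{tasym}
|dt|^2_h=1+O(e^{-t}),\qquad\Delta_ht=2+O(e^{-t}),\qquad|\nabla^jt|_h=O(1)\quad(j\geq1).
\end{equation}
For large $R$ the domain $V_R=\{t\leq R\}\subset H$ is the complement of a boundary collar in $V$. It is thus a copy of $V$, and its volume is $O(e^{2R})$.

Extend $\rho$ from a punctured neighborhood of $\Sigma$ to a smooth positive function on $M-\Sigma$, and set $k=\rho^{-2}g$. For some $t_0$, the end $\{t\geq t_0\}$ of $(M-\Sigma,k)$ is isometric to the corresponding end of $H\times S^3$. In particular $s_k=0$ there.

\medskip
\noindent\textbf{Step 2. A supersolution which is eventually constant.}
Let $\varphi>0$ solve $L_g\varphi=1$ on $M$, and put $u_0=\rho^2\varphi$. By (\ref{cov}) and the smoothness of $\varphi$,
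\begin{equation}\label{uzero}
L_ku_0=\rho^4=e^{-4t},\qquad |u_0|+|\nabla u_0|_k+|\nabla^2u_0|_k\leq Ce^{-2t}.
\end{equation}
Let $\theta=1-\beta(t-t_0)$. Then $L_k\theta$ has compact support, so we can fix $a>0$ such that $L_k(u_0+a\theta)>0$ everywhere.

For large $R$, and a constant $K$ chosen below, put
$$\eta=Ke^{-2R},\qquad v=\eta\, b(t-R),\qquad u=a\theta+\beta(t-R)\,u_0 .$$
Replace $k$ by $k_v$ on the end, and call the resulting metric $\tilde k$. Once $K$ is fixed, we have $\eta\leq\frac1{12}$ for large $R$. Then (\ref{tasym}) and Lemma \ref{bump} give $s_{\tilde k}\geq\eta b$ on the end, where $b=b(t-R)$. In the next paragraph $C$ is independent of $K$ and $R$.

We claim that $L_{\tilde k}u\geq0$.
\begin{itemize}
\item For $t\leq R-5\pi$ we have $L_{\tilde k}u=L_k(u_0+a\theta)>0$.
\item For $t\geq R+1$ we have $u=a$, so $L_{\tilde k}u=as_{\tilde k}\geq0$.
\item For $R\leq t\leq R+1$, (\ref{lap}) and (\ref{uzero}) give
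$$L_{\tilde k}u\geq a\eta\, b(1)-Ce^{-2R}=(aK\,b(1)-C)\,e^{-2R}.$$
We fix $K$ so that this is positive.
\item For $R-5\pi\leq t\leq R$, (\ref{lap}), (\ref{uzero}) and $b+|b'|\leq2\sqrt b$ give
$$L_{\tilde k}u\geq e^{-4R}-C\eta\sqrt b\,e^{-2R}+a\eta b\geq e^{-4R}\left(1-\frac{C^2\eta}{4a}\right).$$
This is positive for large $R$.
\end{itemize}

Let $M_0=\{t\leq R+18\}\subset M-\Sigma$. The function $u$ is positive on $M_0$ and constant near $\partial M_0$. Hence for every $\psi\in L^2_1(M_0)$, with no boundary condition,
$$\int_{M_0}(5|d\psi|^2+s_{\tilde k}\psi^2)\,d\mu_{\tilde k}=\int_{M_0}\left(5u^2\Big|d\frac\psi u\Big|^2+\frac{L_{\tilde k}u}{u}\,\psi^2\right)d\mu_{\tilde k}.$$
The right side vanishes only for $\psi=0$. So the first Neumann eigenvalue of $L_{\tilde k}$ on $M_0$ is positive.

The metric $\tilde k$ differs from $k$ only on $\{|t-R|\leq5\pi\}$. There $k$ is conformally flat and locally symmetric, and $\tilde k-k=O(\eta)$ in $C^4$. So $W$, $\nabla W$ and $\nabla^2W$ are $O(\eta)$, and by (\ref{dens}) this region contributes
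$$O(\eta^2e^{2R})=O(e^{-2R})$$
to the energy. The rest of $M_0$ contributes at most $\E(g)$, by conformal invariance. We now fix $R$ so large that the added energy is as small as we wish.

\medskip
\noindent\textbf{Step 3. Attaching a knot complement.}
The manifold $H$ is the interior of a handlebody, so Theorem \ref{ps} applies to it. Take embeddings $\iota_j:V_{R+19}\rightarrow N_j$ with $\iota_j^*h_j\rightarrow h$ in $C^\infty$. On the part $\{t\geq R+16\}$ of $M_0$, where $v=0$, replace $h$ by
$$\beta(t-R-16)\,h+\big(1-\beta(t-R-16)\big)\,\iota_j^*h_j .$$
The new metrics on $M_0$ converge to $\tilde k$ in $C^4$. Fix $j$ so large that the first Neumann eigenvalue on $M_0$ is still positive and the energy has changed by as little as we wish.

Near $\partial M_0$ the metric is now $\iota_j^*h_j+g_{S^3}$. Apply Lemma \ref{cusp} to the meridian filling $\hat N_j=S^3$, with a compact set containing $\iota_j(V_{R+19})$. Let $\iota$ be the restriction of $\iota_j$ to $V_{R+18}\cong V$. We obtain a metric on $E\times S^3$ which has nonnegative scalar curvature, has arbitrarily small energy, and fits together with the metric on $M_0$. This defines a metric $g'$ on
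$$M'=M_0\cup(E\times S^3)$$
with $\E(g')<\E(g)+\epsilon$.

If $\lambda>0$ is the first Neumann eigenvalue on $M_0$, then
$$Q_{g'}(\psi)\geq\lambda\int_{M_0}\psi^2d\mu_{g'}+5\int_{E\times S^3}|d\psi|^2d\mu_{g'} .$$
Since $M'$ is connected, the right side is positive for $\psi\neq0$. Thus $Y(M',[g'])>0$, and Theorem \ref{glue} follows after smoothing $g'$. \qed

\section{Proof of Theorem \ref{main}}

We first construct manifolds with $\hnu=0$ and free fundamental group, by collapsing circle actions. They realize the characteristic numbers of any simply connected 6-manifold. Theorem \ref{glue} then removes their fundamental group and their superfluous homology.

\subsection{Connected sums and circle actions}

The next lemma is an equivariant form of the connected sum construction of \cite{GL, Ko87}.

\begin{Lemma}\label{neck}
Let $(M,g)$ be closed and connected with $Y(M,[g])>0$. Let a compact group $G$ act isometrically, and let $F\subset M$ be a finite invariant set. For every $\epsilon>0$ there is a $G$-invariant metric of positive scalar curvature on $M-F$, with energy less than $\E(g)+\epsilon$, whose ends are unit cylinders $S^5\times[0,\infty)$. The group permutes the ends, acting orthogonally on $S^5$ and trivially on $[0,\infty)$.
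\end{Lemma}
\begin{proof}
By Lemma \ref{approx} we may assume that $g$ is Euclidean in normal coordinates near $F$. Let $\rho>0$ be an invariant function on $M-F$ which equals the distance to $F$ near $F$. Put $t=-\log\rho$ and $k=\rho^{-2}g$. The ends of $k$ are unit cylinders, on which $s_k=20$.

Define $u_0$ and $\theta$ as in Step 2 above. Then $L_ku_0>0$, and $L_k\theta\geq0$ outside a compact set. So $L_k(u_0+a\theta)>0$ for a small $a>0$. Since $u_0=O(e^{-2t})$ together with its derivatives, the function $u=a\theta+\beta(t-R)u_0$ satisfies $L_ku>0$ for large $R$. By (\ref{cov}), the metric $a^{-1}uk$ has the required properties.
\end{proof}

Truncating and gluing the cylinders gives the analogue of Kobayashi's inequality \cite{Ko85},
\begin{equation}\label{sum}
\hnu(M_1\#M_2)\leq\hnu(M_1)+\hnu(M_2).
\end{equation}

Let $\mathsf Q=\{z_0^2+\cdots+z_4^2=0\}\subset\CP^4$ be the quadric. We call $\CP^3$, $\mathsf Q$ and $\CP^2\times S^2$, with either orientation, the \textit{models}.

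\begin{Lemma}\label{models}
For each model $B$ there is $m\geq1$ with $\hnu(B\#m(S^1\times S^5))=0$.
\end{Lemma}
\begin{proof}
The standard metric of $B$ has positive scalar curvature. It admits an isometric circle action with a finite fixed set $F$, and a free orientation-reversing isometric involution $\sigma$ commuting with the action:
\begin{itemize}
\item On $\CP^3$, take the weights $(1,-1,2,-2)$ and $\sigma[z]=[-\bar z_1:\bar z_0:-\bar z_3:\bar z_2]$.
\item On $\mathsf Q$, take the circle in $SO(5)$ which rotates two orthogonal planes with speeds 1 and 2. Let $\sigma$ be complex conjugation.
\item On $\CP^2\times S^2$, take the weights $(0,1,2)$ on $\CP^2$ together with a rotation of $S^2$. Let $\sigma$ be the antipodal map of $S^2$.
\end{itemize}
Apply Lemma \ref{neck} with $G=S^1\times\Z_2$. Truncate all cylinders at the same length, and identify the boundary spheres in pairs by $\sigma$. Since $\sigma$ reverses orientation, the result is $P=B\#m(S^1\times S^5)$ with $m=|F|/2$. It has a metric $g$ of positive scalar curvature which is invariant under a circle action without fixed points.

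Let $g_\delta$ be obtained from $g$ by multiplying lengths along the orbits by $\delta\in(0,1]$, as in \cite{CG}. In a flow box of the action,
$$g_\delta=\check g+\delta^2f^2(d\vartheta+\omega)^2,$$
where the metric $\check g$, the function $f$ and the 1-form $\omega$ live on a local transversal. Hence
$$s_{g_\delta}=s_{\check g}-2f^{-1}\Delta_{\check g}f-\tfrac12\delta^2f^2|d\omega|^2\geq s_g>0 .$$
In the coordinate $\vartheta'=\delta\vartheta$ the metric is $\check g+f^2(d\vartheta'+\delta\omega)^2$. So its curvature and the derivatives of its curvature are bounded as $\delta\rightarrow0$. The volume is $\delta\,\mathrm{Vol}(g)$, and therefore $\E(g_\delta)\rightarrow0$.
\end{proof}

\subsection{Topology of simply connected 6-manifolds}

Homology and cohomology have integer coefficients unless stated otherwise. We rely on the following classification; see also \cite{OV}.

\begin{Theorem}[Wall \cite{Wall}, Jupp \cite{Jupp}]\label{jupp}
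Two smooth closed oriented simply connected 6-manifolds with torsion-free homology are diffeomorphic if they have the same $b_3$, and there is an isomorphism of their second cohomology groups which preserves the triple cup product, the class $w_2$, and the linear form $x\mapsto\langle p_1x,[M]\rangle$.
\end{Theorem}

A standard surgery argument reduces Theorem \ref{main} to the case $H_3=0$.

\begin{Lemma}\label{reduce}
Every closed simply connected 6-manifold is obtained, by finitely many surgeries on 2-spheres, from a simply connected one with $H_3=0$.
\end{Lemma}
\begin{proof}
Let $0\neq\alpha\in H_3(M)$. By the theorems of Hurewicz and Whitney, $\alpha$ is represented by an embedded $S^3$. Its normal bundle is trivial because $\pi_2(SO(3))=0$. The third homology of the complement is the subgroup $\alpha^\perp$ of classes having zero intersection with $\alpha$. Surgery on this sphere therefore gives a simply connected manifold $M_1$ with
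$$H_3(M_1)=\alpha^\perp/\Z\alpha .$$
Either the rank has dropped, or the rank is unchanged and the torsion subgroup has become smaller. So we reach $H_3=0$ after finitely many steps. The inverse of each step is a surgery on a 2-sphere.
\end{proof}

For the rest of this subsection, fix a closed oriented simply connected $M$ with $H_3(M)=0$. Its homology is torsion-free, since $\mathrm{Tor}\,H_2\cong\mathrm{Tor}\,H_3$ by duality. Put $\mathsf H=H^2(M)$ and $\mathsf H^*=\mathrm{Hom}(\mathsf H,\Z)$. Choose an integral lift $c\in\mathsf H$ of $w_2(M)$, taking $c=0$ if $M$ is spin and $c$ primitive otherwise.

A \textit{marking} of a closed oriented 6-manifold $P$ is a homomorphism $f:\mathsf H\rightarrow H^2(P)$ with $f(c)\equiv w_2(P)\pmod 2$. It has a transpose $f_*:H_2(P)\rightarrow\mathsf H^*$, and \textit{invariants}
$$\mu(x,y,z)=\langle f(x)f(y)f(z),[P]\rangle,\qquad p(x)=\langle p_1(P)f(x),[P]\rangle .$$
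These are additive under connected sums and change sign with the orientation. The manifold $M$ itself is marked by the identity. The integrality of the index of the spin$^c$ Dirac operator gives
\begin{equation}\label{cong}
\mu(w,w,w)\equiv p(w)\pmod{48}\qquad\text{for all }w\in c+2\mathsf H .
\end{equation}

Let $\mathsf h$ denote the hyperplane class and $\mathsf a$ the generator of $H^2(S^2)$. For $l,l'\in\mathsf H^*$ the models have the following markings.
$$
\begin{array}{c|c|c|c|c}
\text{model}&f(x)&\text{condition}&\mu(x,x,x)&p(x)\\ \hline
\CP^3&l(x)\mathsf h&l(c)\text{ even}&l(x)^3&4l(x)\\
\mathsf Q&l(x)\mathsf h&l(c)\text{ odd}&2l(x)^3&2l(x)\\
\CP^2\times S^2&l(x)\mathsf h+l'(x)\mathsf a&l(c)\text{ odd},\ l'(c)\text{ even}&3l(x)^2l'(x)&3l'(x)
\end{array}
$$
We write $\CP^3[l]$, $\mathsf Q[l]$ and $(\CP^2\times S^2)[l,l']$ for the corresponding pairs $(\mu,p)$.

\begin{Lemma}\label{generate}
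The invariants of $M$ are an integral linear combination of the invariants of marked models.
\end{Lemma}
\begin{proof}
Choose a basis $x_1,\cdots,x_r$ of $\mathsf H$ if $c=0$, and a basis $x_0=c,x_1,\cdots,x_r$ otherwise. Let $e_i$ be the dual basis, and write $\mu_{ijk}=\mu(x_i,x_j,x_k)$. Below, the letters $i,j,k$ denote distinct positive indices. Starting with the pair $(\mu,p)$ of $M$, we subtract multiples of the models until we reach zero. The congruence (\ref{cong}) persists throughout.

Suppose first that $c\neq0$. Applying (\ref{cong}) to $c+2y$, $c-2y$ and $c$ shows that $\mu(c,y,y)$ is even for all $y$. So $\mu_{0ii}$ and $\mu_{000}$ are even at each stage. We eliminate, in this order,
\begin{itemize}
\item $\mu_{0ij}$, using $(\CP^2\times S^2)[e_0+e_i,e_j]$;
\item $\mu_{0ii}$, using $\mathsf Q[e_0+e_i]$;
\item $\mu_{00i}$, using $(\CP^2\times S^2)[e_0,e_i]$;
\item $\mu_{000}$, using $\mathsf Q[e_0]$.
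\end{itemize}
No step disturbs a coefficient that has already been eliminated.

Thus in both cases we may assume that $\mu(c,\cdot,\cdot)=0$. Then (\ref{cong}) becomes
\begin{equation}\label{cong2}
p(c)\equiv0\pmod{48},\qquad4\mu(y,y,y)\equiv p(y)\pmod{24}.
\end{equation}
Eliminate $\mu_{ijk}$ using $\CP^3[e_i+e_j+e_k]$. Taking $y=x_i+x_j$ in (\ref{cong2}) gives $\mu_{iij}\equiv\mu_{ijj}\pmod2$. The two models $\CP^3[e_i\pm e_j]$ have $(\mu_{iij},\mu_{ijj})=(\pm1,1)$, so they eliminate both coefficients. Then eliminate $\mu_{iii}$ using $\CP^3[e_i]$.

Now $\mu=0$. By (\ref{cong2}), $p$ is an integral combination of the forms $24e_i$ and, if $c\neq0$, of $48e_0$. These are realized by
$$8\,\CP^3[e_i]-\CP^3[2e_i]=(0,24e_i),\qquad27\,\mathsf Q[e_0]-\mathsf Q[3e_0]=(0,48e_0).\qedhere$$
\end{proof}

Call a connected marked manifold $(P,f)$ \textit{admissible} if
\begin{itemize}
\item $\pi_1(P)$ is a free group, $H_2(P)$ is free abelian, and $b_3(P)=0$;
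\item $f_*$ is surjective, and $(P,f)$ has the same invariants as $M$.
\end{itemize}

\begin{Lemma}\label{step}
Let $(P,f)$ be admissible with $\ker f_*\neq0$, and let $g$ be a metric on $P$ with $Y(P,[g])>0$. For every $\epsilon>0$ there is a simply connected admissible $(P',f')$ with $b_2(P')=b_2(P)-1$, which has a metric $g'$ with $Y(P',[g'])>0$ and $\E(g')<\E(g)+\epsilon$.
\end{Lemma}
\begin{proof}
The kernel of $f_*$ is a direct summand of $H_2(P)$, so it contains a primitive class $\alpha$. This class is spherical, because $\pi_1(P)$ is free.

Let $m$ be the rank of $\pi_1(P)$, and let $V$ be a handlebody of genus $m$. Choose a map $V\rightarrow P$ inducing an isomorphism on $\pi_1$. Restrict it to $\Sigma=\partial V$, take the connected sum with a sphere representing $\alpha$, and perturb the result to an embedding $\Sigma\subset P$. Then $[\Sigma]=\alpha$, and $\pi_1(\Sigma)\rightarrow\pi_1(P)$ is identified with $\pi_1(\Sigma)\rightarrow\pi_1(V)$. The normal bundle of $\Sigma$ is trivial, since
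$$\langle w_2(P),\alpha\rangle\equiv(f_*\alpha)(c)=0 .$$

Let $(P',g')$ be given by Theorem \ref{glue}. The manifold
$$X=(P\times[0,1])\cup_{\Sigma\times D^4\times\{1\}}(E\times D^4)$$
is an oriented cobordism from $P$ to $P'$, and it is homotopy equivalent to $P\cup_\Sigma E$. Removing $\Sigma$ from $P$ does not change $\pi_1$. So van Kampen's theorem shows that $\pi_1(P')$ and $\pi_1(X)$ both equal the pushout of
$$\pi_1(V)\longleftarrow\pi_1(\Sigma)\longrightarrow\pi_1(E).$$
This pushout is $\pi_1(S^3)=1$.

By excision, $H_*(X,P)\cong H_*(E,\Sigma)\cong H_*(S^3,\iota(V))$. These groups are free, and vanish except in degrees 2 and 3. The boundary map $H_2(X,P)\rightarrow H_1(P)\cong H_1(V)$ is that of the pair $(S^3,\iota(V))$, and hence is an isomorphism. The boundary map $H_3(X,P)=\Z\rightarrow H_2(P)$ has image $\Z\alpha$. Therefore
$$H_2(X)=H_2(P)/\Z\alpha .$$
By Lefschetz duality, $H_i(X,P')\cong H^{7-i}(X,P)=0$ for $i\leq3$. So $H_2(P')\cong H_2(X)$ is free of rank $b_2(P)-1$. Moreover
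$$\chi(P')=\chi(P)-\chi(\Sigma)=(2-2m+2b_2(P))-(2-2m)=2+2b_2(P'),$$
which shows that $b_3(P')=0$.

Each class $f(x)$ vanishes on $\alpha$, so it extends uniquely to a class $\tilde f(x)\in H^2(X)$. Since $X$ is simply connected and $H_2(P)\rightarrow H_2(X)$ is surjective, the restriction $H^2(X;\Z_2)\rightarrow H^2(P;\Z_2)$ is injective. Hence $\tilde f(c)\equiv w_2(X)\pmod 2$. The restriction $f'$ of $\tilde f$ to $P'$ is thus a marking, and $f'_*$ is surjective. Its invariants equal those of $(P,f)$, because characteristic numbers are cobordism invariants.
\end{proof}

\subsection{Main proof}

By Lemma \ref{reduce} and Corollary \ref{surgery}, we may assume that $H_3(M)=0$.

By Lemma \ref{generate}, some connected sum of marked models has the same invariants as $M$. We enlarge it by pairs of oppositely oriented copies of marked models, which does not change the invariants. We add such a pair for each $\CP^3[e_i]$ with $i\geq1$, for $\mathsf Q[e_0]$ if $c\neq0$, and for $\CP^3[0]$. Then $f_*$ is surjective and has nonzero kernel.

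Now replace each summand $B$ by the manifold $B\#m(S^1\times S^5)$ of Lemma \ref{models}. This leaves $H^2$ and the invariants unchanged. We obtain an admissible $(P,f)$ with $\ker f_*\neq0$, and $\hnu(P)=0$ by (\ref{sum}).

Let $\epsilon>0$, and put $d=b_2(P)-b_2(M)\geq1$. Start with a metric on $P$ having $Y>0$ and $\E<\epsilon/(d+1)$. Apply Lemma \ref{step} $d$ times, each time adding less than $\epsilon/(d+1)$ to the energy. The result is a simply connected admissible $(P',f')$ with $b_2(P')=b_2(M)$, and a metric $g'$ on it with $Y(P',[g'])>0$ and $\E(g')<\epsilon$.

The map $f'_*$ is a surjection between free abelian groups of the same rank, so $f'$ is an isomorphism. It preserves the triple cup product, $w_2$ and $p_1$. Since $H_2(P')$ is free and $b_3(P')=0$, the homology of $P'$ is torsion-free. By Theorem \ref{jupp}, $P'$ is diffeomorphic to $M$. A conformal change makes the scalar curvature of $g'$ positive and does not affect $\E$. \qed

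\section{Applications and examples}

\subsection{Failure of the conformal sphere theorem}

The manifolds $k(S^2\times S^4)$ are simply connected and have $\chi=2k+2$. Theorem \ref{main} therefore has the following consequence.

\begin{Corollary}
Let $\epsilon>0$ and $k\geq1$. There is a closed simply connected Riemannian 6-manifold with
$$s_g>0,\qquad\chi(M)=2k+2,\qquad\E(g)<\epsilon .$$
In particular:
\begin{description}
\item[(i)] There is no constant $C$ such that $\chi(M)\leq C(1+\E(g))$ for all closed 6-manifolds with $Y(M,[g])>0$.
\item[(ii)] There is no $\delta>0$ such that the conditions $Y(M,[g])>0$ and $\E(g)<\delta\,\chi(M)$ force $M$ to be covered by a rational homology sphere.
\end{description}
\end{Corollary}

\begin{Example}
By Theorem \ref{cgy}, the Fubini--Study metric minimizes $\mathcal W$ among the metrics of positive scalar curvature on $\CP^2$, since it gives equality in the pinching condition. By contrast,
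$$\nu_+(\CP^3)=\nu_+(\CP^2\times S^2)=\nu_+(S^2\times S^2\times S^2)=0 .$$
Thus the symmetric Einstein metrics on these manifolds are not minimizers. In fact there are no minimizers at all, because $S^6$ is the only closed simply connected conformally flat 6-manifold \cite{Ku}.
\end{Example}

\subsection{Fundamental groups}

Small energy and positive scalar curvature place no restriction on the fundamental group either.

\begin{Theorem}
Let $G$ be a finitely presented group, and let $\epsilon>0$ and $k\in\mathbb N$. There is a closed oriented Riemannian 6-manifold $(M,g)$ with
$$\pi_1(M)\cong G,\qquad\chi(M)\geq k,\qquad s_g>0,\qquad\E(g)<\epsilon .$$
\end{Theorem}
\begin{proof}
Take a presentation of $G$ with $m\geq1$ generators and $r\geq1$ relators. The manifold $P=m(S^1\times S^5)$ has $\hnu(P)=0$ by (\ref{sum}). Let $V$ be a handlebody of genus $r$, and choose a map $V\rightarrow P$ which sends the free generators of $\pi_1(V)$ to the relators. Perturb its restriction to $\Sigma=\partial V$ to an embedding. The normal bundle is trivial, as $P$ is spin.

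Apply Theorem \ref{glue}. The fundamental group of the resulting manifold $P'$ is the pushout of $\pi_1(P)\leftarrow\pi_1(\Sigma)\rightarrow\pi_1(E)$. The first map factors through $\pi_1(V)$, and the pushout of $\pi_1(V)\leftarrow\pi_1(\Sigma)\rightarrow\pi_1(E)$ is trivial. So $\pi_1(P')$ is the quotient of $\pi_1(P)$ by the normal closure of the image of $\pi_1(V)$, which is $G$.

Finally take the connected sum with enough copies of $S^2\times S^4$, using Theorem \ref{main} and (\ref{sum}).
\end{proof}

\section{Final remarks}

Our metrics contain highly collapsed regions, and the construction gives no positive lower bound for their Yamabe constants. There is thus no conflict with pinching theorems in which the curvature is assumed small in comparison with $Y(M,[g])$.

The difference between dimensions 4 and 6 can be seen in Theorem \ref{glue}. A surface in a 6-manifold has codimension 4. This is large enough for Lemma \ref{approx}, and it makes the model end $H\times S^3$ scalar-flat. For a surface in a 4-manifold the model end is $H\times S^1$, which has negative scalar curvature.

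We have not determined $\nu_+$ for a given 6-manifold with nontrivial fundamental group, since the manifolds of the last theorem may depend on $\epsilon$. Nor do we know whether Theorem \ref{main} extends to all simply connected manifolds of dimension $n\geq7$ that admit positive scalar curvature and have vanishing Pontryagin numbers.

\end{document}
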